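\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[centering,margin=1.2in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Qq}{\mathcal Q}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
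\newcommand{\ep}{\epsilon}
\newcommand{\La}{\Lambda}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}

\title[Spectra of Quantized Double Bruhat Cells]{Quantum Integrable Systems on Affine Double Bruhat Cells and Their Spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a spectral theorem for quantized double Bruhat cells of affine Kac-Moody groups. It holds in every affine type, for every positive Planck constant and for all couplings. If the two Weyl group elements indexing the cell have full support, then the quantum Hamiltonians and their modular duals have a common orthonormal eigenbasis with discrete joint spectrum exactly when both elements are straight. We deduce that the relativistic periodic Toda lattices of all affine types, and the Goncharov-Kenyon systems of all Newton polygons, are given by commuting self-adjoint operators with discrete joint spectrum. We also prove a Weyl law for this spectrum.
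\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the spectral problem for quantum integrable systems on double Bruhat cells of affine Kac-Moody groups. The basic example is the relativistic periodic Toda lattice \cite{Rui}. Williams \cite{Wil} realized it on a cell indexed by two Coxeter elements, and so obtained an analogue in each untwisted affine type. Fock and Marshakov \cite{FM} showed that longer words in type $A$ give the dimer systems which Goncharov and Kenyon \cite{GK} attach to convex lattice polygons. After quantization the Hamiltonians become difference operators on $L^2(\RR^g)$. They commute with each other and with a modular dual family, built from the Langlands dual algebra.

We prove that the two families have a common orthonormal eigenbasis with discrete joint spectrum, for every affine type, every positive Planck constant and all couplings. More precisely, if $u$ and $v$ involve all simple reflections, then the cell indexed by $(u,v)$ has this property if and only if $u$ and $v$ are straight (Theorem \ref{thm:main}). Here $w$ is called straight if $\ell(w^j)=j\ell(w)$ for all $j>0$. Coxeter elements are straight, and every Newton polygon comes from a straight pair. For dimer systems the commuting self-adjoint operators are simply the Friedrichs extensions (Theorem \ref{thm:dimer}). In all these cases we find the asymptotic density of the joint eigenvalues (Theorem \ref{thm:weyl}).

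Commutativity as an algebraic identity is known: see \cite{Eti} for affine Toda operators and \cite{GK} for dimers. A discrete joint spectrum is presupposed by the exact quantization conditions conjectured in \cite{HM,FHM}. For one degree of freedom, discreteness was proved for various polygons by Kashaev and Mari\~no \cite{KM} and by Laptev, Schimmer and Takhtajan \cite{LST}. The closed Toda chain of type $A$ has been studied through separation of variables and Baxter operators \cite{KLS,BKP}; see \cite{JKL} for a recent construction of such operators from mutations. The open chain of type $A$, which has continuous spectrum, was diagonalized in \cite{SS}. To our knowledge, even the existence of commuting self-adjoint extensions was open for general polygons and for general affine types. We do not prove the conjectured quantization conditions here, nor simplicity of the spectrum.

There are two obstacles. Symmetric operators which commute on a dense domain need not have commuting self-adjoint extensions \cite{Nel}. Moreover, outside type $A$ the Hamiltonians can have negative coefficients. We overcome the second obstacle by writing one Hamiltonian as a sum of squares. For the first we use the factorization dynamics of \cite{HKKR}, which quantizes to a unitary operator $\tau$ by the method of \cite{FG}. The sum of squares confines the orbits of $\tau$, so $\tau$ has pure point spectrum, though its eigenspaces might be infinite-dimensional. Varying a coupling constant splits them, to first order, into finite-dimensional pieces. On each piece the Hamiltonians act by commuting Hermitian matrices. This step combines the weak commutant of \cite{Pow} with a Trotter-Kato argument. Our proof of the Weyl law uses coherent states, as in \cite{LST}.

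Section \ref{sec:background} collects facts about quantum affine algebras and the quantum dilogarithm. In Section \ref{sec:cells} we quantize the cells, their Hamiltonians and their dynamics. Section \ref{sec:confining} establishes the confinement estimate. Section \ref{sec:spectral} contains the spectral theorem and its applications to dimers and to Toda lattices.

\section{Background on Quantum Affine Algebras and Quantum Tori}\label{sec:background}

In this section we fix notation and record the algebraic and analytic facts used later. The letter $C$ denotes constants which may change from line to line.

\subsection{Quantum Affine Algebras}

Let $\fg$ be an affine Kac-Moody algebra, twisted or not, with simple roots indexed by $I=\{0,\dots,r\}$. Modulo the null root $\delta$, the simple roots are vectors $\al_i$ spanning an $r$-dimensional Euclidean space $\fa$. They satisfy one relation $\sum_i\theta_i\al_i=0$, with $\theta_i>0$. The scale of the inner product plays the role of the Planck constant. We put
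\[
(\al_i,\al_i)=2b_i^2,\qquad b=\min_i b_i,\qquad q_i=e^{\pi\ii b_i^2},\qquad q=e^{\pi\ii b^2}.
\]
The coroots $\al_i^\vee=\al_i/b_i^2$ form such a system for the Langlands dual algebra, with $b_i$ replaced by $b_i^{-1}$. Type $A$ will always mean $A_r^{(1)}$. We fix a diagram automorphism $\si$ of order $d$, which is a rotation in type $A$ and the identity otherwise. It acts orthogonally on $\fa$, with fixed space $\fa^\si$.

Let $U_q$ be the quantum affine algebra without derivation, with $q$ regarded for the moment as an indeterminate. Its Chevalley generators are $E_{i,+}$ and $E_{i,-}$, and its finite-dimensional modules have weights in $\fa$. We write $1_\mu$ for the projection to the weight space $V_\mu$. Generators of opposite signs and different indices commute, and on $V_\mu$ we have \cite[23.1.3]{Lus}
\begin{equation}\label{eq:EF}
E_{i,+}^{(m)}E_{i,-}^{(m')}=\sum_{j\ge0}\qbin{m-m'+(\mu,\al_i^\vee)}{j}_{q_i}E_{i,-}^{(m'-j)}E_{i,+}^{(m-j)}.
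\end{equation}
We use the symmetric coproduct $E_{i,\pm}\mapsto E_{i,\pm}\otimes K_i^{1/2}+K_i^{-1/2}\otimes E_{i,\pm}$. By the $q$-binomial theorem, $E_{i,\pm}^{(j)}$ acts on $V_\mu\otimes V'_{\mu'}$ as
\begin{equation}\label{eq:coproduct}
\sum_{m+m'=j}q_i^{(m\mu'-m'\mu,\,\al_i^\vee)/2}\,E_{i,\pm}^{(m)}\otimes E_{i,\pm}^{(m')}.
\end{equation}
Let $V_z$ be the twist of $V$ by $E_{i,\pm}\mapsto z^{\pm1}E_{i,\pm}$.

In type $A$, an \emph{admissible} module is an exterior power of the vector representation. It has a basis $e_S$ indexed by the subsets $S\subset\ZZ/(r+1)$ of a given size. Each generator moves one element to a neighboring vacant position with coefficient $1$, and $\si$ rotates subsets. In the other types, an admissible module is a finite-dimensional module with a weight basis in which all divided powers have entries in $\ZZ[q^{\pm1}]$ that are invariant under $q\mapsto q^{-1}$. The fundamental modules of \cite{Kas} are examples.

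\begin{lemma}\label{lem:flip}
If $V,V'$ are admissible and $x\in U_q$, then $1_\mu x\si$ has the same trace on $V_z\otimes V'_{z'}$ and on $V'_{z'}\otimes V_z$.
\end{lemma}

\begin{proof}
For $\si=1$ this follows from the commutativity of the Grothendieck ring of finite-dimensional modules \cite{FR,Her}. In type $A$, for generic $z/z'$ the two modules are irreducible and isomorphic \cite{Kas}. Normalize the isomorphism to flip one tensor $e_S\otimes e_{S'}$ with $S$ and $S'$ nested. Applying maximal divided powers and using \eqref{eq:coproduct}, we see that it flips all such tensors. Since $\si$ permutes them, the isomorphism commutes with $\si$ by Schur's lemma.
\end{proof}

\subsection{Quantum Tori}

An \emph{observable} on $\Hh=L^2(\RR^g)$ is a real linear combination of $1$, the positions $x_j$ and the momenta $\frac1{2\pi\ii}\partial_j$. We write
\[
[\ga,\ga']=\tfrac1{2\pi\ii}\{\ga,\ga'\},\qquad X_\ga=e^{2\pi\ga},\qquad X_\ga[\psi]=\|X_{\ga/2}\psi\|^2\in[0,\infty].
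\]
Let $\Hh^1$ be the common domain of all observables, with the graph norm. Let $\Dd$ be the common domain of all the $X_\ga$. They preserve $\Dd$ and satisfy there the quantum torus relations
\begin{equation}\label{eq:torus}
X_\ga X_{\ga'}=e^{-\pi\ii\{\ga,\ga'\}}X_{\ga+\ga'}.
\end{equation}

\begin{lemma}\label{lem:shift}
Let $c=\{\ga,\xi\}$. Let $G$ be holomorphic with at most exponential growth on the strip $|\im y|\le|c|/2$, and bounded on $\RR$. If $X_\ga[\psi]<\infty$ and $a\in\RR$, then in $[0,\infty]$
\[
X_{\ga+a\xi}[G(\xi)\psi]=\|e^{\pi a\xi}\,G(\xi-\ii c/2)X_{\ga/2}\psi\|^2.
\]
\end{lemma}

\begin{proof}
This is clear if $c=0$. Otherwise conjugation by $e^{\pi\ii a\xi^2/c}$ turns $\ga$ into $\ga+a\xi$, and absorbing this factor into $G$ reduces us to $a=0$. When $\xi$ is realized as a multiplication operator, the domain of $X_{\ga/2}$ is the Hardy space of a strip. So for $G_\eta=Ge^{-\eta y^2}$ we have
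\[
X_{\ga/2}G_\eta(\xi)\psi=G_\eta(\xi-\ii c/2)X_{\ga/2}\psi.
\]
Let $\eta\downarrow0$. If the right side of the lemma is finite, the claim follows because $X_{\ga/2}$ is closed. If the left side is finite, the displayed vector equals $e^{-\eta(\xi-\ii c/2)^2}X_{\ga/2}G(\xi)\psi$ and stays bounded. The right side is then finite by Fatou's lemma.
\end{proof}

Taking $G=1$ shows that $X_\ga[\psi]$ is a convex function of $\ga$. Next, consider the product of the operators $e^{-\eta y^2}$ as $y$ runs over the positions and momenta. By the same commutation rule it maps $\Hh$ into $\Dd$, and as $\eta\downarrow0$ it tends strongly to $1$ in the graph norm of each $X_\ga$. Hence $\Dd$ is a core for each $X_\ga$, and a form core for each finite sum of the closed forms $X_\ga[\,\cdot\,]$. In particular such a form sum is the Friedrichs extension of its restriction to $\Dd$.

We say that a set \emph{positively spans} a vector space if it generates it as a convex cone. A finite sum $N=\sum_{\ga\in\Gamma}X_\ga$ is \emph{confining} if $\Gamma$ positively spans the observables modulo constants. By convexity we then have $X_{\pm\eta y}[\psi]\le CN[\psi]$ for each position or momentum $y$ and all small $\eta$. Thus the sets $\{N[\psi]\le C\}$ are compact in $\Hh^1$.

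\subsection{The Quantum Dilogarithm}

We need the following standard properties of Faddeev's function $\Phi_b=\Phi_{1/b}$ \cite{FKV,FG}. It is holomorphic and nonvanishing for $|\im y|<(b+b^{-1})/2$, and $\Phi_b^{\pm1}$ grow at most exponentially on closed substrips. It satisfies
\[
\overline{\Phi_b(y)}=\Phi_b(\bar y)^{-1},\qquad \Phi_b(y-\ii b/2)=(1+e^{2\pi by})\,\Phi_b(y+\ii b/2).
\]
For real $y$, the functions $\Phi_b(y)^{\pm1}$ extend holomorphically to $\re b>0$. They are bounded in $y$, locally uniformly in $b$.

For real $b$ and $y$ we have $\Phi_b(y)=\exp\bigl(2\pi\ii\int_{-\infty}^yf_b\bigr)$. Here $f_b$ is the convolution of $(2\pi b)^{-1}\log(1+e^{2\pi by})$ with the probability density $\frac{\pi}{2b}\cosh^{-2}(\pi y/b)$. Consequently
\[
\max(y,0)<f_b(y)\le\max(y,0)+C,\qquad f_b(y+c)\le e^{2\pi b|c|}f_b(y).
\]

\begin{lemma}\label{lem:kick}
Let $U=\Phi_b(\xi)$, $c=\{\ga,\xi\}$ and $\psi\in\Hh^1$. Then $U$ is a unitary operator preserving $\Hh^1$, and $U^*\ga U=\ga+cf_b(\xi)$. If $|c|\le1$, then
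\[
|\langle U\psi,e^{2\pi\ii\ga}U\psi\rangle-\langle\psi,e^{2\pi\ii\ga}\psi\rangle|\le C|c|\,\langle\psi,f_b(\xi)\psi\rangle.
\]
\end{lemma}

\begin{proof}
The first assertions follow from $\Phi_b'=2\pi\ii f_b\Phi_b$. Since $e^{2\pi\ii\ga}$ conjugates $\xi$ to $\xi+c$, we have
\[
U^*e^{2\pi\ii\ga}U-e^{2\pi\ii\ga}=f_b(\xi)^{1/2}G(\xi)e^{2\pi\ii\ga}f_b(\xi)^{1/2},\qquad G(y)=\frac{\Phi_b(y+c)/\Phi_b(y)-1}{f_b(y)^{1/2}f_b(y+c)^{1/2}}.
\]
The bounds on $f_b$ give $|G|\le C|c|$.
\end{proof}

\section{Quantized Double Bruhat Cells}\label{sec:cells}

In this section we describe the monomials on a reduced double Bruhat cell as closed walks in $\fa$. In this language the Poisson bracket, the Hamiltonians and the dynamics are all given by local formulas.

\subsection{Walks}

A \emph{double word} is a sequence of $n$ letters, the $k$th having a color $i_k\in I$ and a sign $\ep_k$. Each of its two subwords of constant sign spells an element $s_i\cdots s_j\si$ of the extended affine Weyl group. We call these elements $u$ for the negative letters and $v$ for the positive ones. A word is \emph{full} if its colors meet every $\si$-orbit in $I$. The double word as a whole is always assumed to be full.

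\begin{defn}
A \emph{walk} $\ga$ consists of weights $\mu_0,\dots,\mu_n\in\fa$ and real numbers $m_1,\dots,m_n$ such that
\[
\mu_{k-1}=\mu_k+\ep_km_k\al_{i_k},\qquad \mu_n=\si\mu_0.
\]
Put $h_k=\frac12(\mu_{k-1}+\mu_k,\al_{i_k})$. The vector space $\La$ of walks carries the skew form
\[
\{\ga,\ga'\}=\tfrac12\sum_k(h_km_k'-m_kh_k'),
\]
whose kernel we denote by $Z$. A \emph{quantization} is a bracket-preserving linear map from $\La$ to the observables on some $L^2(\RR^g)$ which identifies $\La/Z$ with the observables modulo constants.
\end{defn}

We fix a quantization and write $\ga$ also for the corresponding observable. The values it assigns to $Z$ are the couplings. Adding any linear functional on $\La$ gives another quantization.

To compare with \cite[Section 4.2]{Wil}, recall that each letter there carries a symplectic leaf of $SL_2$, with a diagonal and an off-diagonal coordinate. A walk stands for the monomial with degrees $h_k/b_{i_k}^2$ and $m_k$ in these coordinates. These are the monomials which descend to the cell of the loop group modulo conjugation by the Cartan subgroup, and our form is a constant multiple of their Poisson bracket. We omit the central extension, which only adds a variable conjugate to an element of $Z$.

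The differences $(\mu_{k-1},\mu_{k-1}')-(\mu_k,\mu_k')=\ep_k(h_km_k'+m_kh_k')$ sum to zero. Therefore
\begin{equation}\label{eq:bracket}
\{\ga,\ga'\}=\sum_{\ep_k=+}h_km_k'-\sum_{\ep_k=-}m_kh_k'=\sum_{\ep_k=-}h_km_k'-\sum_{\ep_k=+}m_kh_k'.
\end{equation}
For $\nu\in\fa^\si$ let $p_\nu$ be the constant walk with weight $\nu$ and all $m_k=0$. These walks commute with each other, and
\begin{equation}\label{eq:p}
\{p_\nu,\ga\}=(\nu,\beta(\ga)),\qquad\text{where }\beta(\ga)=\sum_{\ep_k=+}m_k\al_{i_k}.
\end{equation}
Modulo constant walks, a walk is determined by the $m_k$. The only condition on them is that $\sum_k\ep_km_k\al_{i_k}$ be orthogonal to $\fa^\si$. Equivalently, for some $c\in\RR$ and all $\si$-orbits $O\subset I$,
\begin{equation}\label{eq:balance}
\sum_{i_k\in O}\ep_km_k=c\,\theta_O,\qquad\text{where }\theta_O=\sum_{i\in O}\theta_i.
\end{equation}

\subsection{Straight Words}

A word $(j_1,\dots,j_l)$ is \emph{straight} if its infinite continuation by $j_{k+l}=\si(j_k)$ is reduced. For a reduced word of $w=s_{j_1}\cdots s_{j_l}\si$, this says that $w$ is straight.

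A \emph{billiard} for one of the two subwords is a walk with $h_k=0$ at the letters of that subword and $m_k=0$ at the other letters. Thus its weight is reflected at each letter of the subword. By \eqref{eq:bracket}, billiards lie in $Z$. A billiard is \emph{positive} if $m_k>0$ at every letter of the subword.

\begin{lemma}\label{lem:billiard}
A subword is straight if and only if it has a positive billiard.
\end{lemma}

\begin{proof}
Let $w$ be the element it spells, and consider the affine roots $\beta_k=s_{j_1}\cdots s_{j_{k-1}}\al_{j_k}$ for $k\ge1$. A billiard is determined by a weight $\mu_0$ fixed by $w$, and its steps are the numbers $(\mu_0,\beta_k^\vee)$, up to a common sign. So we must decide whether some $w$-fixed $\nu\in\fa$ has $(\nu,\beta_k)>0$ for all $k$.

If so, no two of the $\beta_k$ are opposite, and the infinite word is reduced. Conversely, some power $w^a$ is a translation, acting on roots by $\beta\mapsto\beta+(\nu,\beta)\delta$. Here $\nu$ is fixed by $w$, and $\beta_{k+al}=\beta_k+(\nu,\beta_k)\delta$. If the infinite word is reduced, the $\beta_k$ are positive and distinct, which forces $(\nu,\beta_k)>0$.
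\end{proof}

By \eqref{eq:balance}, a nonempty straight word is full. Call a positive letter $k$ and a negative letter $l$ \emph{linked} if their colors lie in the same $\si$-orbit. For a linked pair let $\xi_{kl}$ be a walk with $m_k=m_l=1$ and all other steps zero. It is well defined modulo constant walks.

\begin{lemma}\label{lem:span}
Suppose both subwords are nonempty and straight. Let $\ell$ be a linear functional on $\La$ which vanishes on $Z$ and on the constant walks. If $\ell(\xi_{kl})\le0$ for all linked pairs, then $\ell=0$.
\end{lemma}

\begin{proof}
Take positive billiards $\ga^\pm$ for the two subwords. By \eqref{eq:balance} we can scale them so that their steps with colors in $O$ sum to $\theta_O$. Modulo constant walks,
\[
\ga^++\ga^-=\sum_O\ \sum_{i_k,i_l\in O}\theta_O^{-1}\,m_k(\ga^+)\,m_l(\ga^-)\,\xi_{kl}.
\]
The left side lies in $Z$ and the coefficients are positive, so $\ell(\xi_{kl})=0$ for all linked pairs. The $\xi_{kl}$ and the constant walks span the subspace $c=0$ of \eqref{eq:balance}, and $\ga^+$ spans a complement.
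\end{proof}

\subsection{Hamiltonians}

Give each letter its own quantum torus. It has symbols $X_{(m,h)}$ which multiply as in \eqref{eq:torus}, for the bracket $\frac12(hm'-mh')$. The tori of different letters commute. As the double word is full, the map $\ga\mapsto(m_k,h_k)_k$ is injective, so the quantum torus of $\La$ lies in their tensor product. For an admissible module $V$ put
\[
L_k=\sum_{\mu}\sum_{m\ge0}E_{i_k,\ep_k}^{(m)}1_\mu\otimes X_{(m,\ (\mu,\al_{i_k})+\ep_kmb_{i_k}^2)},\qquad H_V(z)=\tr_{V_z}(L_1\cdots L_n\si).
\]
Then $H_V(z)$ is a finite sum of terms $c_\ga(q)z^{\sum\ep_km_k}X_\ga$, in which $\ga$ is a walk with all $m_k\ge0$. The coefficients $c_\ga(q)$ become real when $q=e^{\pi\ii b^2}$. The \emph{Hamiltonians} are the coefficients of the powers of $z$ in the $H_V(z)$. They quantize the coefficients of evaluation characters used in \cite{Wil}.

Replacing $\al_i$ by $\al_i^\vee$ and $m_k$ by $b_{i_k}^2m_k$ leaves $\La$ and its bracket unchanged. The same construction for the Langlands dual algebra therefore gives a second family in the same quantum torus, the \emph{dual Hamiltonians}.

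\begin{prop}\label{prop:commute}
The Hamiltonians and the dual Hamiltonians generate a commutative real algebra $\Aa$, which acts on $\Dd$ by symmetric operators.
\end{prop}

\begin{proof}
The phase produced by multiplying an entry of $L_k$ for $V$ by an entry of $L_k$ for $V'$ is the power of $q_{i_k}$ in \eqref{eq:coproduct}. Hence these products are the entries of $L_k$ for $V\otimes V'$, and the same holds for any product of the matrices $L_k$. Thus $H_V(z)H_{V'}(z')$ is the trace on $V_z\otimes V'_{z'}$, and the Hamiltonians commute by Lemma \ref{lem:flip}. So do the dual ones.

A walk $\ga$ occurring in a Hamiltonian has $m_k\in\ZZ$ and $h_k\in b_{i_k}^2\ZZ$. A walk $\ga'$ occurring in a dual Hamiltonian has $m_k'\in b_{i_k}^{-2}\ZZ$ and $h_k'\in\ZZ$. By \eqref{eq:bracket} their bracket is an integer, so $X_\ga$ and $X_{\ga'}$ commute.
\end{proof}

\subsection{Factorization Dynamics}

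We use two moves on double words. A \emph{rotation} brings the last letter to the front and applies $\si^{-1}$ to its color. It induces an evident identification of walks, preserving the bracket and the Hamiltonians.

A \emph{swap} exchanges a positive letter $k$ with a negative letter $k+1$. We identify walks by keeping the step attached to each letter, and all weights except $\mu_k$. The number $h$ of each of the two letters then increases by $(\al_{i_k},\al_{i_{k+1}})$ times the step of the other, so the bracket is preserved. If the two colors differ, the Hamiltonians are unchanged.

Suppose both colors equal $i$. Let $\xi$ be the walk with $m_k=m_{k+1}=1/b_i$, whose other steps vanish and whose only nonzero weight is $\mu_k$. The definition of the bracket gives
\begin{equation}\label{eq:M}
\{\ga,\xi\}=b_iM,\qquad M=\tfrac12(\mu_{k-1}+\mu_{k+1},\al_i^\vee)=m_k-m_{k+1}+(\mu_{k+1},\al_i^\vee).
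\end{equation}

Call $V$ \emph{small} if $(|(\mu,\al_i^\vee)|-1)b_i^2<1$ for all its weights $\mu$ and all $i$. For a Hamiltonian $A=\sum c_\ga(q)X_\ga$, let $\Qq(A)$ be the common domain of the forms $X_\ga[\,\cdot\,]$ for which $c_\ga$ is not the zero Laurent polynomial. On it we have the Hermitian form $A[\psi]=\sum c_\ga X_\ga[\psi]$.

\begin{lemma}\label{lem:swap}
Let $A$ and $A'$ be corresponding Hamiltonians of a small module, before and after a swap of two letters of color $i$. Then $\Phi_{b_i}(\xi)$ maps $\Qq(A)$ onto $\Qq(A')$, and $A'[\Phi_{b_i}(\xi)\psi]=A[\psi]$.
\end{lemma}

\begin{proof}
We treat one line of exponents $\ga+jb_i\xi$ at a time. On such a line the integer $M$ is constant. Let $a(y)$ and $a'(y)$ be the generating functions, in powers $y^j$, of the coefficients of $A$ and $A'$ on the line. Comparing \eqref{eq:EF} with \eqref{eq:M} gives $a=\Pi_Ma'$, where
\[
\Pi_M(y)=\sum_{j\ge0}\qbin{M}{j}_{q_i}y^j.
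\]
For $M\ge0$ this is $\prod_{j=1}^M(1+q_i^{M+1-2j}y)$, and $\Pi_{-M}=1/\Pi_M$. Choose $\ga$ so that $a$ and $a'$ are polynomials with nonzero constant term for generic $q$. Then $\deg a=\deg a'+M$.

By \eqref{eq:M} and smallness, $|M|b_i<b_i+b_i^{-1}$. So Lemma \ref{lem:shift} applies to $\Phi_{b_i}^{\pm1}$, and the difference equation gives
\[
|\Phi_{b_i}(x-\ii Mb_i/2)|^2=\Pi_M(e^{2\pi b_ix}).
\]
In particular $\Pi_M(y)$ is comparable to $(1+y)^M$ for $y\ge0$. Given $\psi\in\Qq(A)$, let $\Theta$ be the spectral measure of $e^{2\pi b_i\xi}$ in the vector $X_{\ga/2}\psi$. Then
\[
X_{\ga+jb_i\xi}[\psi]=\int y^j\,d\Theta,\qquad X_{\ga+jb_i\xi}[\Phi_{b_i}(\xi)\psi]=\int y^j\,\Pi_M(y)\,d\Theta.
\]
The first integral is finite for $0\le j\le\deg a$, hence the second is finite for $0\le j\le\deg a'$. The line contributes $\int a\,d\Theta=\int a'\Pi_M\,d\Theta$ to both forms. The same argument applies to the inverse operator.
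\end{proof}

From now on the positive letters come first. A \emph{round} consists of swapping every positive letter past every negative one and then rotating the positive letters back to the front. This is the factorization map $g_+g_-\mapsto g_-g_+$ of \cite{HKKR}. A round keeps the step of each letter and adds $\si^{-1}\beta(\ga)$ to $\mu_0$. After $d$ rounds we return to the original word, and $\ga$ has become $\ga+p_{d\bar\beta(\ga)}$. Here the bar denotes orthogonal projection to $\fa^\si$.

Let $p^2$ be the sum of the $p_\nu^2$ over an orthonormal basis of $\fa^\si$, and put $\tau_\circ=e^{\pi\ii dp^2}$. By \eqref{eq:p},
\[
\tau_\circ^*\,\ga\,\tau_\circ=\ga-p_{d\bar\beta(\ga)}.
\]
Let $\xi_1,\dots,\xi_K\in\La$ be the walks attached to the successive swaps of equal colors during these $d$ rounds. We write $\Phi$ and $f$ for $\Phi_{b_i}$ and $f_{b_i}$ when they are applied to a $\xi_s$ of color $i$.

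\begin{defn}
The \emph{evolution operator} is the unitary operator
\[
\tau=\tau_\circ\,\Phi(\xi_K)\cdots\Phi(\xi_1).
\]
\end{defn}

Since $\Phi_b=\Phi_{1/b}$, the dual system has the same walks $\xi_s$ and the same operator $\tau$. By Lemma \ref{lem:swap}, if $A$ comes from a small module then
\begin{equation}\label{eq:invariant}
\tau\,\Qq(A)=\Qq(A),\qquad A[\tau\psi]=A[\psi].
\end{equation}
For other modules we have the following substitute.

\begin{prop}\label{prop:weak}
For all $A\in\Aa$, $j\in\ZZ$ and $\phi,\phi'\in\Dd$,
\[
\langle A\phi',\tau^j\phi\rangle=\langle\phi',\tau^jA\phi\rangle.
\]
\end{prop}

\begin{proof}
Since $\Aa$ is commutative and preserves $\Dd$, it suffices to treat generators. By duality we may take $A$ to be a Hamiltonian. If its module is small, the claim follows by polarizing \eqref{eq:invariant}.

In general, multiply all $\al_i$ by $\rho>0$ and identify walks by dividing the steps by $\rho$. This changes neither the bracket, nor $\tau_\circ$, nor the $\xi_s$. It replaces $\Phi_{b_i}$ by $\Phi_{\rho b_i}$, and it replaces each term $c_\ga(q)X_\ga$ of $A$ by $c_\ga(e^{\pi\ii\rho^2b^2})X_{\rho\ga}$. The operators $\Phi_{\rho b_i}(\xi_s)^{\pm1}$ are bounded holomorphic functions of $\rho$ near the positive axis, and $X_{\rho\ga}\phi$ is entire in $\rho$. So both sides of the identity are real analytic in $\rho$. They agree for small $\rho$, when the module is small, and hence they agree for all $\rho$.
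\end{proof}

\section{A Conserved Confining Hamiltonian}\label{sec:confining}

We now show that for straight words one element of $\Aa$ dominates a confining form. This is where the types must be treated separately.

\subsection{Type $A$}

Here every admissible module is small for every $b$, and all nonzero coefficients $c_\ga$ equal $1$. Let $H$ be the sum of all the Hamiltonians and all the dual Hamiltonians.

\begin{prop}\label{prop:typeA}
In type $A$, if both subwords are straight (one may be empty), then $H$ is confining.
\end{prop}

\begin{proof}
Consider walks with weights in $\RR^{r+1}$, the simple roots being differences of cyclically consecutive basis vectors. They map linearly onto $\La$, and the constant walk $\mathbf 1$ with weight $(1,\dots,1)$ maps to zero. The conditions $\mu_k\in[0,1]^{r+1}$ and $m_k\ge0$ define a polytope of such walks.

The equations of a walk express conservation of flow in a directed graph. So this is a circulation polytope, and its vertices are integral. Its integral points are the closed paths through the bases $e_S$, that is, the exponents of the Hamiltonians.

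Lift positive billiards $\ga^\pm$ to $\RR^{r+1}$, taking zero for an empty subword. For small $\eta>0$ the walk $\frac12\mathbf 1+\eta(\ga^++\ga^-)$ satisfies all the inequalities strictly, and it maps into $Z$. Thus in $\La/Z$ the origin is interior to the convex hull of the exponents.
\end{proof}

\subsection{The Remaining Types}

Now $\si=1$. Let $I_\circ=\{i:b_i=b\}$, and let $\Delta\subset\fa$ be the Weyl group orbit of $\{\al_i:i\in I_\circ\}$. By the Cauchy-Schwarz inequality, $|(\mu,\al_i^\vee)|\le1$ for $\mu\in\Delta$ unless $\mu=\pm\al_i$. Let $V^\circ$ have the basis $e_\mu$ ($\mu\in\Delta$) and $o_i$ ($i\in I_\circ$), where $e_\mu$ has weight $\mu$ and $o_i$ has weight zero. With $[2]=q+q^{-1}$, put
\begin{align*}
E_{i,\pm}e_\mu&=e_{\mu\pm\al_i}&&\text{if }(\mu,\al_i^\vee)=\mp1,\\
E_{i,\pm}e_{\mp\al_i}&=o_i,\quad E_{i,\pm}o_i=[2]e_{\pm\al_i}&&\text{if }i\in I_\circ,\\
E_{i,\pm}o_j&=e_{\pm\al_i}&&\text{if }i,j\in I_\circ\text{ and }(\al_j,\al_i^\vee)=-1.
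\end{align*}
All other actions on basis vectors are zero. These are the formulas for the quasi-minuscule module \cite[5A.2]{Jan}, applied to the affine diagram; compare \cite{BFKL}.

The $\mathfrak{sl}_2$ relations are immediate. For $i\ne j$, the products $E_{i,+}E_{j,-}$ and $E_{j,-}E_{i,+}$ vanish except in two cases. The first is that $\al_i\perp\al_j$, and then they clearly agree. The second is that $i,j\in I_\circ$ are adjacent, and then both send $e_{\al_j}\mapsto e_{\al_i}$ and $e_{-\al_i}\mapsto e_{-\al_j}$ and kill the other basis vectors. The Serre relations hold automatically in an integrable module \cite[Appendix B]{KMPY}. So $V^\circ$ is admissible, and it is small when $b<1$.

Put $H=H_{V^\circ}(1)$. Expanding the trace writes $H$ as a sum over closed \emph{paths}. At each letter a path either stays at its basis vector or makes a \emph{step} to another one. All steps have coefficient $1$, except that a step of color $i$ out of $o_i$ has coefficient $[2]=2\cos\pi b^2$, which may be negative. Let $\Gamma$ be the set of walks of those paths which visit no $o_i$.

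\begin{prop}\label{prop:squares}
As forms on $\Dd$ we have $\sum_{\ga\in\Gamma}X_{\ga/2}\le H+C$, with $C$ independent of $b$ and of the quantization. If both subwords are nonempty and straight, the left side is confining.
\end{prop}

\begin{proof}
For $i\in I_\circ$, the set $\Sigma_i=\{e_{\al_i},o_i,e_{-\al_i}\}$ spans a module for $E_{i,\pm}$. Let $U_i$ be the two-dimensional module for $E_{i,\pm}$ with weights $\pm\al_i/2$. We let the other generators act by zero on both modules. Then $U_i\otimes U_i$ is the sum of the span of $\Sigma_i$ and a trivial module, and $e_{\pm\al_i}$ are the tensor squares of the basis vectors of $U_i$.

Consider any product of consecutive matrices $L_k$. By the product rule in the proof of Proposition \ref{prop:commute}, we have the following.
\begin{enumerate}
\item Its entry on $\Sigma_i$ between two of the vectors $e_{\pm\al_i}$ is the square of the corresponding entry on $U_i$.
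\item Its trace on $\Sigma_i$ is the square of its trace on $U_i$, minus $1$.
\end{enumerate}

Call a step \emph{internal} if for some $i$ it has color $i$ and both its ends lie in $\Sigma_i$. \emph{Mark} a step if it is not internal, or if it ends at some $o_i$ and the next step is not internal. Marked steps have coefficient $1$. We group the paths according to their marked steps, recording the letter, source and target of each.

Between two cyclically consecutive marked steps, a path of a given group behaves in one of two ways. It may be forced to stay put. Otherwise it runs through an arbitrary sequence of internal steps in some $\Sigma_i$, with prescribed ends among $e_{\pm\al_i}$. The sum over the group is therefore a product of factors involving disjoint sets of letters. Each factor is either a monomial or an entry as in (1). These factors commute, so the sum is a square $Y^2$, where $Y$ is a sum of monomials $X_{\ga/2}$ with coefficient $1$. The $\ga$ which occur belong to the paths of the group whose unmarked steps are all double steps $e_{\mp\al_i}\mapsto e_{\pm\al_i}$.

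A path with no marked step is either constant outside all the $\Sigma_i$, or confined to one $\Sigma_i$. The former contributes the square of a monomial, and the latter are summed by (2). Altogether
\[
H+|I_\circ|=\sum_YY^2,
\]
where each $Y$ is a sum of monomials, and $X_{\ga/2}$ occurs in some $Y$ for every $\ga\in\Gamma$. The inequality now follows from $Y^2\ge2Y-1$.

The set $\Gamma$ contains $p_\mu$ for all $\mu\in\Delta$. For each linked pair it also contains a positive multiple of $\xi_{kl}$, modulo constant walks: start at $e_\mu$ with $(\mu,\al_{i_k}^\vee)>0$, reflect at the letter $l$, and return at the letter $k$. A functional on $\La/Z$ which is nonpositive on $\Gamma$ thus vanishes on the constant walks, and is zero by Lemma \ref{lem:span}. So $\Gamma$ positively spans $\La/Z$.
\end{proof}

\subsection{The Orbit Estimate}

For $t\in\RR$, modify the quantization by adding the functional $\ga\mapsto t\sum_{\ep_k=+}b_{i_k}m_k$. We indicate this by a subscript $t$. The functional vanishes on the constant walks and takes the value $t$ on each $\xi_s$, so
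\[
\tau_t=\tau_\circ\,\Phi(\xi_K+t)\cdots\Phi(\xi_1+t).
\]

\begin{prop}\label{prop:orbit}
Suppose both subwords are nonempty and straight. There are an element $H\in\Aa$, a confining form $N$ and a constant $C$ with the following property. If $|t|\le1$, $\phi\in\Dd$, and $B$ is a Laurent polynomial in $\tau_t$, then
\[
N[B\phi]\le C\re\langle B\phi,B(H_t+C)\phi\rangle.
\]
In type $A$ we may take $N=H$ to be the form of Proposition \ref{prop:typeA}.
\end{prop}

\begin{proof}
Suppose first that we are in type $A$, or that $b<1$. Then $H$ comes from small modules. By Proposition \ref{prop:typeA} or \ref{prop:squares}, there is a confining $N$ with $N\le C(H_t+C)$ on $\Dd$ for $|t|\le1$. This inequality extends to the form domain of $H$, because $\Dd$ is dense there and $N$ is lower semicontinuous. By \eqref{eq:invariant} the vector $B\phi$ lies in that domain, and
\[
H_t[B\phi]=H_t[B^*B\phi,\phi]=\langle B\phi,BH_t\phi\rangle.
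\]

If $b>1$, apply this to the dual system, for which $\min_ib_i^{-1}<1$. Finally let $b=1$, and rescale the roots by $\rho\in[\frac12,1)$ as in Proposition \ref{prop:weak}. By convexity, $N$ and $C$ can be chosen independently of $\rho$. As $\rho\uparrow1$, the operator $\tau_t$ converges strongly and $H_t\phi$ converges in norm. The inequality passes to the limit by lower semicontinuity.
\end{proof}

\section{The Spectral Theorem}\label{sec:spectral}

We now diagonalize $\Aa$. We then treat dimer systems, compute the density of the spectrum, and specialize to Toda lattices.

\subsection{Discreteness of the Joint Spectrum}

\begin{defn}
A \emph{discrete diagonalization} of $\Aa$ is an orthonormal basis $\{\psi_j\}$ of $\Hh$ together with homomorphisms $\lambda_j:\Aa\to\RR$, such that
\[
\langle\psi_j,A\phi\rangle=\lambda_j(A)\langle\psi_j,\phi\rangle\qquad(A\in\Aa,\ \phi\in\Dd),
\]
and such that $|\lambda_j(A)|\to\infty$ for some $A\in\Aa$.
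\end{defn}

Given one, let $\hat A$ be the diagonal operator with eigenvalues $\lambda_j(A)$. It is a self-adjoint extension of $A|_\Dd$. These extensions have commuting spectral projections, and their joint spectrum is discrete with finite multiplicities.

\begin{thm}\label{thm:main}
Let $\fg$ be any affine Kac-Moody algebra and let $b>0$. Fix a double word both of whose subwords are full, and any quantization. Then $\Aa$ has a discrete diagonalization if and only if both subwords are straight. In that case the $\psi_j$ may be taken to be eigenvectors of $\tau$ such that, with $H$ and $N$ as in Proposition \ref{prop:orbit},
\begin{equation}\label{eq:eigenbound}
N[\psi_j]\le C(\lambda_j(H)+C).
\end{equation}
\end{thm}

\begin{proof}
Suppose both subwords are straight. Call a bounded operator $B$ \emph{good at $t$} if for all $A\in\Aa$ and $\phi,\phi'\in\Dd$,
\[
\langle A_t\phi',B\phi\rangle=\langle\phi',BA_t\phi\rangle,\qquad N[B\phi]\le C\re\langle B\phi,B(H_t+C)\phi\rangle.
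\]
Here $C$ is the constant of Proposition \ref{prop:orbit}. By that proposition and Proposition \ref{prop:weak}, Laurent polynomials in $\tau_t$ are good at $t$ for $|t|\le1$. Scalar multiples of good operators are good. If $t_j\to t$, then a strong limit of operators good at $t_j$ is good at $t$. We will produce finite-rank projections which are good at $0$ and sum to the identity.

For $\phi\in\Dd$ the form $N$ is bounded on the orbit $\{\tau^j\phi\}$, so this orbit is precompact. Hence $\tau$ has pure point spectrum. Let $\omega$ be an eigenvalue, with eigenspace $\Hh_\omega$ and projection $P_\omega$. By the mean ergodic theorem $P_\omega$ is good at $0$. In particular $\Hh_\omega\cap\Hh^1$ contains $P_\omega\Dd$ and is dense in $\Hh_\omega$.

Put $U_s=\Phi(\xi_{s-1})\cdots\Phi(\xi_1)$, and consider the positive symmetric operator
\[
F=\sum_{s=1}^KU_s^*f(\xi_s)U_s
\]
with domain $\Hh^1$. The difference quotients $t^{-1}(\tau_t-\tau)$ are uniformly bounded as maps $\Hh^1\to\Hh$, and they converge strongly to $2\pi\ii\,\tau F$ as $t\to0$. Let $F_\omega$ be the operator $P_\omega F$ on $\Hh_\omega\cap\Hh^1$.

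Fix $\zeta$ with $\re\zeta>0$, and for $0<t\le1$ put
\[
B_t=t\,(1-e^{-t\zeta}\bar\omega\tau_t)^{-1}.
\]
These operators are uniformly bounded. Expanding in a geometric series shows that $B_t$ is good at $t$. So for $\phi\in\Dd$ the vectors $\chi_t=B_t\phi$ lie in a compact subset of $\Hh^1$. Let $\chi$ be a limit point in $\Hh^1$ as $t\downarrow0$. From $(1-e^{-t\zeta}\bar\omega\tau_t)\chi_t=t\phi$ we see that $\chi\in\Hh_\omega$. Applying $t^{-1}P_\omega$ to the same equation gives
\[
\frac{1-e^{-t\zeta}}{t}P_\omega\chi_t-e^{-t\zeta}\bar\omega P_\omega\frac{\tau_t-\tau}{t}\chi_t=P_\omega\phi,
\]
and in the limit $(\zeta-2\pi\ii F_\omega)\chi=P_\omega\phi$. Thus $\zeta-2\pi\ii F_\omega$ has dense range. Being positive, $F_\omega$ is therefore essentially self-adjoint. Writing $\bar F_\omega$ for its closure, we conclude that $\chi$ is unique and that
\[
B_t\longrightarrow(\zeta-2\pi\ii\bar F_\omega)^{-1}P_\omega\quad\text{strongly as }t\downarrow0.
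\]
This limit is then good at $0$.

By Lemma \ref{lem:virial} below, $\bar F_\omega$ has compact resolvent. Its eigenprojection $P$ for an eigenvalue $\kappa$ has finite rank. It is the strong limit of $\eta(\eta+2\pi\ii\kappa-2\pi\ii\bar F_\omega)^{-1}P_\omega$ as $\eta\downarrow0$, so it is good at $0$. As $\omega$ and $\kappa$ vary, these projections sum to the identity.

Fix one such $P$. We have $P\Dd=P\Hh$, because $P$ has finite rank. If $P\phi=0$, then $\langle\phi',PA\phi\rangle=\langle A\phi',P\phi\rangle=0$ for all $\phi'$, so $PA\phi=0$. Hence the rule $\pi(A)P\phi=PA\phi$ defines a representation of $\Aa$ on $P\Hh$. The first condition of goodness says that each $\pi(A)$ is Hermitian. Since $\Aa$ is commutative, $P\Hh$ has an orthonormal basis of joint eigenvectors, and together these bases give the $\psi_j$. The second condition of goodness, applied to a $\phi$ with $P\phi=\psi_j$, is \eqref{eq:eigenbound}. A compact set contains no infinite orthonormal family, so $\lambda_j(H)\to\infty$.

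Conversely, suppose one subword is not straight. By the symmetry in \eqref{eq:bracket} we may assume it is the positive one. Let $\La_+$ be the space of walks with $m_k=0$ at the negative letters, and let $h(\ga)$ be the vector of the $h_k$ at the positive letters. For $\ga_0\in\La_+$ and any $\ga$ we have $\{\ga_0,\ga\}=\sum_{\ep_k=+}h_k(\ga_0)m_k(\ga)$.

We claim that for some $\ga_0\in\La_+$ the vector $h(\ga_0)$ is nonzero with nonnegative entries. If not, Stiemke's theorem of the alternative gives a strictly positive vector orthogonal to $h(\La_+)$. The step vectors of the walks in $\La_+$ form the orthogonal complement of $\{h(p_\nu):\nu\in\fa^\si\}$. So our positive vector is the step vector of some $\ga_1\in\La_+$, and $\ga_1$ commutes with $\La_+$. By skew-symmetry $h(\ga_1)$ is orthogonal to all step vectors, so $h(\ga_1)=h(p_\nu)$ for some $\nu$. Then $\ga_1-p_\nu$ is a positive billiard, contradicting Lemma \ref{lem:billiard}.

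Now $\{\ga_0,\ga\}\ge0$ for every exponent $\ga$ occurring in $\Aa$. Also $\ga_0\notin Z$, because it has a positive bracket with some $\xi_{kl}$. For a unit vector $\phi\in\Dd$, the vectors $e^{2\pi\ii a\ga_0}\phi$ therefore tend weakly to zero as $a\to+\infty$, while $\|Ae^{2\pi\ii a\ga_0}\phi\|$ stays bounded for each $A\in\Aa$. So no element of $\Aa$ has a self-adjoint extension with compact resolvent.
\end{proof}

\begin{lemma}\label{lem:virial}
Suppose both subwords are nonempty and straight. For each $R$, the unit eigenvectors $\psi\in\Hh^1$ of $\tau$ with $\langle\psi,F\psi\rangle\le R$ form a precompact subset of $\Hh$.
\end{lemma}

\begin{proof}
Extend $\xi_s$ to all $s\in\ZZ$ by $\xi_{s+K}=\tau_\circ^*\xi_s\tau_\circ$. For a swap of color $i$, this is $\xi_s$ minus the constant walk with weight $d\bar\al_i/b_i$. During $d$ rounds every linked pair is swapped with equal colors at least once. So a functional on $\La/Z$ which is nonpositive on all the $\xi_s$ vanishes on the constant walks, and is zero by Lemma \ref{lem:span}. Hence for some $s_0$ the $\xi_s$ with $|s|\le s_0$ positively span $\La/Z$. We restrict $s$ to this range, and all constants below are independent of $\psi$.

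Put $\psi^{1}=\psi$ and $\psi^{s+1}=\Phi(\xi_s)\psi^s$, and write $\langle\,\cdot\,\rangle_s$ for the expectation in $\psi^s$. As $\psi$ is an eigenvector, $\psi^{s+K}$ is a multiple of $\tau_\circ^{-1}\psi^s$. Thus the numbers $\langle f(\xi_s)\rangle_s$ are $K$-periodic in $s$, and each is at most $R$.

By Lemma \ref{lem:kick}, $|\langle\xi_s\rangle_s-\langle\xi_s\rangle_1|\le C$. Since $f(y)\ge y$, the numbers $\langle\xi_s\rangle_1$ are bounded above. By positive spanning they are also bounded below. Since $|y|\le2f(y)-y$, it follows that $\langle|\xi_s|\rangle_s\le C$. Hence $|1-\langle e^{2\pi\ii a\xi_s}\rangle_s|\le C|a|$. The estimate in Lemma \ref{lem:kick} transfers this to $\psi^1$, and so for small $a$
\[
\|e^{2\pi\ii a\xi_s}\psi-\psi\|^2\le C|a|.
\]
The $\xi_s$ span the observables modulo constants. Our set is therefore equicontinuous under both translations and modulations, and is precompact by the Kolmogorov-Riesz criterion.
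\end{proof}

\begin{remark}
The extensions $\hat A$ are canonical. Indeed $\hat A$ is the only self-adjoint extension of $A|_\Dd$ which commutes with the projections $P$, and these depend only on the family $\tau_t$. That family is the same for the dual system. So $\fg$ with parameters $b_i$ and its Langlands dual with parameters $b_i^{-1}$ have the same eigenfunctions. Outside type $A$, the element $H$ in the theorem belongs to the original family if $b\le1$ and to the dual family if $b>1$.
\end{remark}

\subsection{Dimer Systems}

In type $A$ each Hamiltonian is a sum of positive operators, and the theorem takes a more concrete form. We also need to allow one subword to be empty, since this is what happens for triangular Newton polygons.

\begin{thm}\label{thm:dimer}
In type $A$, fix any double word, any $b>0$ and any quantization. Then the Friedrichs extensions of the Hamiltonians, of the dual Hamiltonians and of their sum $H$ have commuting resolvents. If both subwords are straight, one possibly empty, then these operators have a common eigenbasis. It is a discrete diagonalization of $\Aa$ satisfying \eqref{eq:eigenbound}.
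\end{thm}

\begin{proof}
Let $A$ be one of the listed operators. Suppose first that both subwords are nonempty and straight. The vectors $\psi_j$ of Theorem \ref{thm:main} satisfy $H[\psi_j]<\infty$, so they lie in the form domain of $A$. The identity $A[\psi_j,\phi]=\lambda_j(A)\langle\psi_j,\phi\rangle$ holds for $\phi$ in the form core $\Dd$. So $\psi_j$ is an eigenvector of the Friedrichs extension, and the resolvents commute.

In general, choose a nonzero translation $w$ with diagram part $\si$. The powers $w^{jd+1}$ are straight and have the same diagram part. For large $j$ their reduced words contain any given word as a subsequence. So by inserting letters we can enlarge our double word to one whose subwords are nonempty and straight. Its space of walks $\La'$ contains $\La$ as the subspace on which the new steps vanish.

Take a quantization of $\La'$. By linear algebra, its Hilbert space can be written as $\Hh\otimes L^2(\RR^a)$, so that over $y\in\RR^a$ the space $\La$ acts by the given quantization plus a functional depending affinely on $y$. After adding a functional on $\La'$, we may assume that we recover the given quantization at $y=0$.

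Now add $-t$ times the sum of the new steps to the quantization of $\La'$, and let $t\to+\infty$. All terms involving a new letter tend to zero. So the form of the Hamiltonian corresponding to $A$ decreases to the restriction of the form of $A$ to a form core. By monotone convergence of forms \cite[VIII.3.11]{Kato}, the resolvents converge strongly. Hence the resolvents for $\La$ commute on $\Hh\otimes L^2(\RR^a)$, that is, for almost every $y$. They are norm continuous in $y$, because the forms at $y$ and $y'$ agree up to a factor $e^{\pm C|y-y'|}$. So they commute at $y=0$.

If the subwords are straight, $H$ has compact resolvent by Proposition \ref{prop:typeA}. Its eigenspaces are finite-dimensional and reduce the other operators, which gives the last assertions with $N=H$.
\end{proof}

Fock and Marshakov \cite{FM} attach to a double word of type $A$ a bipartite graph on the torus. Its dimer partition function is the characteristic polynomial of the corresponding loop, and its zig-zag paths are the cycles of $u$ and $v$. Up to central factors, the quantum Hamiltonians of \cite{GK} for this graph are therefore the coefficients of our $H_V(z)$.

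Given a convex lattice polygon, choose lattice coordinates in which it has no vertical side and has width $r+1\ge2$. Its upper and lower boundaries have integral breakpoints and the same ends. By the classification of straight conjugacy classes \cite{HN}, they are the Newton polygons of two straight elements with the same diagram part. The cycles of these elements correspond to the primitive boundary segments, so the graph of this pair has the given polygon.

\begin{corollary}
For every convex lattice polygon, every Planck constant $\hbar=2\pi b^2>0$ and all positive values of the Casimirs, the quantum Goncharov-Kenyon Hamiltonians of this graph and their modular duals have strongly commuting Friedrichs extensions, with discrete joint spectrum.
\end{corollary}

\subsection{The Density of the Spectrum}

Assume $g\ge1$, and let $\{\psi_j\}$ be the basis of Theorem \ref{thm:main} or \ref{thm:dimer}. Let $y\in\RR^{2g}$ denote a point of phase space, and $\ga(y)$ the value at $y$ of the linear part of an observable $\ga$. Given $A\in\Aa$, collect the terms with the same linear part, and put
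\[
A^{\mathrm{trop}}(y)=2\pi\max\Bigl(0,\ \max_\ga\ga(y)\Bigr),
\]
where $\ga$ runs over the terms which survive.

\begin{thm}\label{thm:weyl}
Let $A_1=H$ and $A_2,\dots,A_l\in\Aa$. For every continuous function $G$ on $\RR^l$ with compact support,
\[
\lim_{L\to\infty}L^{-2g}\sum_jG\Bigl(\tfrac{\log(1+|\lambda_j(A_1)|)}L,\dots,\tfrac{\log(1+|\lambda_j(A_l)|)}L\Bigr)=\int_{\RR^{2g}}G\bigl(A_1^{\mathrm{trop}}(y),\dots,A_l^{\mathrm{trop}}(y)\bigr)\,dy.
\]
\end{thm}

\begin{proof}
We may assume $G\ge0$. Let $G_L$ be the diagonal operator whose trace is the sum above. Let $W_y$ be the unitary operator with $W_y^*\ga W_y=\ga+\ga(y)$. Put $\phi_y=W_y\phi_0$, where $\phi_0$ is a normalized Gaussian. Then
\[
\tr G_L=\int\langle\phi_y,G_L\phi_y\rangle\,dy.
\]

We first cut off this integral. The measure $|\langle\phi_y,\psi\rangle|^2dy$ integrates $e^{2\pi\ga(y)}$ to a constant times $X_\ga[\psi]$. Only those $j$ with $|\lambda_j(H)|\le e^{CL}$ contribute to the trace; let $J(L)$ be their number. For them, \eqref{eq:eigenbound} gives
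\[
\int e^{\eta|y|}\,|\langle\phi_y,\psi_j\rangle|^2dy\le Ce^{CL}
\]
for some $\eta>0$. If $R$ and $L$ are large, each of these measures thus has mass at most $e^{-L}$ outside the ball $|y|\le RL$. Since $\sum_j|\langle\phi_y,\psi_j\rangle|^2=1$, it follows that $J(L)\le C(RL)^{2g}$. Hence
\[
L^{-2g}\tr G_L=\int_{|y|\le R}\langle\phi_{Ly},G_L\phi_{Ly}\rangle\,dy+o(1).
\]

Let $A\in\Aa$ be nonzero, and let $y$ avoid finitely many hyperplanes, so that a single term $cX_\ga$ of $A$ maximizes $\ga(y)$. The self-adjoint operators $e^{-2\pi L\ga(y)}W_{Ly}^*\hat AW_{Ly}$ converge to $cX_\ga$ on its core $\Dd$. They therefore converge in the strong resolvent sense. As $cX_\ga$ is injective, the distribution of $L^{-1}\log(1+|\hat A|)$ in the state $\phi_{Ly}$ concentrates at $A^{\mathrm{trop}}(y)$.

So the last integrand converges almost everywhere to the integrand in the theorem. Dominated convergence shows that the limit equals the integral of the latter over $|y|\le R$. This holds for every large $R$, which proves the claim.
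\end{proof}

In particular, the number of eigenvalues of $\hat H$ below $E$ is $O((\log E)^{2g})$. Its resolvent is thus of trace class and has an entire Fredholm determinant.

\subsection{Relativistic Periodic Toda Lattices}

Let $\si=1$, and let $u$ and $v$ be Coxeter elements. These are straight \cite{Spe}, so Theorem \ref{thm:main} applies. For untwisted $\fg$ it diagonalizes the quantizations of all the Coxeter-Toda systems of \cite{Wil}.

The formulas are simplest when both subwords are $(0,1,\dots,r)$. There is then one walk $\xi_i$ for each color. These walks commute, since swaps of unequal colors bring the word to a form in which they involve disjoint sets of letters. By \eqref{eq:p} we may take $\Hh=L^2(\fa)$, with $p=\frac1{2\pi\ii}\nabla$ and
\[
\tau=e^{\pi\ii p^2}\prod_{i=0}^r\Phi_{b_i}\bigl((\al_i,x)/b_i+c_i\bigr)
\]
for real constants $c_i$. Up to translations of $x$, the only coupling in $\tau$ is $\sum_i\theta_ib_ic_i$.

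In type $A$, identify $\fa$ with the sum-zero hyperplane in $\RR^{r+1}$ and read indices modulo $r+1$. The constant coefficient for the vector representation is
\[
\sum_{j}\Bigl(e^{2\pi bp_j}+e^{2\pi b(p_j+x_j-x_{j+1}+c_j)}\Bigr),
\]
the quantum Hamiltonian of the relativistic periodic Toda lattice. By Theorem \ref{thm:dimer}, its Friedrichs extension commutes with those of the higher Hamiltonians and of their modular duals. Their joint spectrum is discrete for every $b$ and every coupling.

\end{document}
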